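\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ran}{ran}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Rigidity and tolerance for zeros of Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z\subset\R^d$ be the set of common zeros of $d$ independent copies of a stationary Gaussian field with bounded spectrum $\Omega$. Peres and Sly showed that Gaussian perturbations of $\Z^d$, $d\ge3$, lose their rigidity at a critical variance. We show that $Z$, which is mixing and may be isotropic, has a rigidity transition in every dimension, and we locate it exactly. If the intensity of $Z$ exceeds $(2\pi)^{-d}|\Omega|$, then the points outside any ball determine the number and the positions of the points inside. If the intensity is smaller, they do not determine even the number. The same method shows that the common zeros of $n\geq2$ independent Gaussian entire functions on $\C^n$ are determined by the zeros outside any ball. They can be recovered from an independent $p$-thinning when $p>1/n!$, while for $p<1/n!$ the thinned process is insertion tolerant.
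\end{abstract}

\maketitle

\section{Introduction}

Let $Z=\{x\in\R^d:F(x)=0\}$, where $F=(F_1,\dots,F_d)$ consists of independent centred Gaussian fields with covariance
\[
\E F_j(x)F_j(y)=\int e^{i\xi\cdot(x-y)}s(\xi)\,d\xi .
\]
We assume that $s$ is an even probability density which is smooth and positive on a bounded open set $\Omega$ and vanishes elsewhere, and that $\partial\Omega$ has Lebesgue measure zero. The point process $Z$ is translation invariant and mixing, and it is isotropic when $s$ is radial. We ask how much the zeros outside a ball reveal about the zeros inside it.

\begin{definition}
A point process $\Pi$ is {\bf rigid} if, for every ball $B$, the number $|\Pi\cap B|$ is almost surely a measurable function of $\Pi\setminus B$. It is {\bf maximally rigid} if the same is true of the configuration $\Pi\cap B$.

Let $X$ be independent of $\Pi$ and uniform in a set of positive finite measure. We call $\Pi$ {\bf insertion tolerant} if the law of $\Pi\cup\{X\}$ is absolutely continuous with respect to that of $\Pi$ for all such $X$, and {\bf insertion singular} if the two laws are mutually singular for all such $X$. The terms {\bf deletion tolerant} and {\bf deletion singular} are defined in the same way, using $\Pi\setminus\{X\}$ for an arbitrary random point $X$ of $\Pi$.
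\end{definition}

These notions come from Holroyd and Soo~\cite{HS} and Ghosh and Peres~\cite{GP}. Most proofs of rigidity construct linear statistics of small variance, a method which works best in dimensions one and two. In dimension $d\ge3$ the Coulomb gas is not rigid~\cite{Thoma}. On the other hand, Peres and Sly~\cite{PS} proved that for $d\geq3$ the lattice $\Z^d$ with i.i.d.\ Gaussian perturbations is rigid when their variance is small and is not rigid when it is large. Their critical variance is not explicit, and their proof of rigidity uses the crystalline structure. Ghosh and Lebowitz~\cite{GL17} raised the problem of understanding how rigidity relates to fluctuations and to the decay of correlations in higher dimensions.

We show that Gaussian zeros have a rigidity transition which requires no lattice and whose location is explicit. Writing $v_d$ for the volume of the unit ball, set
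\[
\rho=\frac{d!\,v_d}{(2\pi)^d}\Big(\det\int\xi\xi^{T}s(\xi)\,d\xi\Big)^{1/2},
\qquad \rho_c=\frac{|\Omega|}{(2\pi)^d}.
\]
By the Kac--Rice formula $\rho$ is the intensity of $Z$. The number $\rho_c$ is the Nyquist density of $\Omega$.

\begin{theorem}\label{t:main}
Let $d\geq1$.
\begin{itemize}
\item If $\rho>\rho_c$ then $Z$ is maximally rigid, and hence insertion and deletion singular.
\item If $\rho<\rho_c$ then $Z$ is not rigid.
\end{itemize}
\end{theorem}

For example, if $s$ is uniform on the shell $\{a<|\xi|<1\}$ then
\[
\frac{\rho}{\rho_c}=\frac{d!}{1-a^d}\left(\frac{1-a^{d+2}}{(d+2)(1-a^d)}\right)^{d/2},
\]
which increases to infinity with $a$. For $d\le5$ there is a critical radius in $(0,1)$. It equals $(7-\sqrt{33})/4$ for $d=1$, $1/\sqrt3$ for $d=2$, and approximately $0.65$ for $d=3$. For $d\ge6$ even the full ball gives a maximally rigid process. In every dimension both phases contain radial densities which are smooth on all of $\R^d$, so that the covariance of $F$ decays faster than any power.

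In dimension one, recovering a signal from its zeros is a classical problem. Logan~\cite{Logan} showed that it is generically possible when the spectrum spans less than an octave, and Bar-David~\cite{BD} gave a negative result for Gaussian processes. Maximal rigidity was previously known for stealthy processes~\cite{GL18}, for some non-stationary Gaussian entire functions~\cite{KN}, and for the intersection points of Poisson hyperplanes~\cite{KL}, which have long-range dependence; see also~\cite{Bj}.

\subsection{Thinning}
Let $Z_p$ be obtained by keeping each point of $Z$ independently with probability $p$. For $p<1$ it is deletion tolerant, since given $F$ a deletion changes one of countably many coins. Insertion has a threshold.

\begin{theorem}\label{t:thin}
Let $0<p<1$.
\begin{itemize}
\item If $p\rho>\rho_c$ then for every ball $B$ the whole of $Z$ is almost surely a measurable function of $Z_p\setminus B$, and $Z_p$ is insertion singular.
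\item If $p\rho<\rho_c$ then $Z_p$ is insertion tolerant.
\end{itemize}
\end{theorem}

For perturbed lattices with a positive density, insertion and deletion tolerance are equivalent~\cite{PS}; here they differ on an interval of parameters. Note also that $\sum_{z\in Z_p}\phi(z)$ has variance at least $p(1-p)\rho\int\phi^2$, so the singularity is invisible to the variance method.

\subsection{Gaussian entire functions}
Let $f=(f_1,\dots,f_n)$ consist of independent copies of $\sum_{\beta}\zeta_\beta z^\beta/\sqrt{\beta!}$, where $z\in\C^n$, $\beta$ runs over multi-indices and the $\zeta_\beta$ are i.i.d.\ standard complex Gaussians. The zero set of $f$ is invariant under translations and unitary maps, and its correlations decay at a Gaussian rate~\cite{BSZ}. For $n=1$, Ghosh and Peres~\cite{GP} proved that the zeros outside a ball determine the number and the sum of the zeros inside, and essentially nothing more. This turns out to be the critical case of the following theorem.

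\begin{theorem}\label{t:gaf}
For $n\ge2$ the zero set of $f$ is maximally rigid. For all $n\ge1$, Theorem~\ref{t:thin} holds for this zero set with $\rho=n!/\pi^n$ and $\rho_c=1/\pi^n$, so that the critical value of $p$ is $1/n!$.
\end{theorem}

We do not settle the critical case $p\rho=\rho_c$, and our method does not locate the critical variance of~\cite{PS}.

The proofs start from a count of dimensions in the spirit of~\cite{Landau,RS}. Below the threshold the count produces a function with spectrum in $\Omega$ which vanishes at all the observed points. As in~\cite{PS}, we then change the underlying randomness in a way that preserves these points, and control the resulting density. Above the threshold the count is not enough, since the conditions imposed by the zeros could be dependent. We rule this out by differentiating along a measure preserving motion of $F$. This is an infinite dimensional form of the argument behind Terracini's lemma~\cite{Ter}. The passage to reconstruction uses a form of the area theorem for erasure codes~\cite{AKB}.

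\subsection{Dimension per unit volume}\label{s:dim}
Translations act on our probability space and preserve the measure. A random point set $A$ is {\bf invariant} if it is translated along with the underlying configuration. We write $\rho(A)$ for its intensity, which is always finite below. For a bounded open set $\Omega'$, let $\PW(\Omega')$ be the space of complex $L^2$ functions whose Fourier transform vanishes outside $\Omega'$. Let $H(A,\Omega')$ be the subspace of those which vanish on $A$.

We work with the Hilbert spaces $\PW(\Omega')\subset L^2(\R^d)$ and $\ell^2(A)^m$. A random operator between two of them is {\bf covariant} if it is measurable, commutes with translations, and has norm bounded by a deterministic constant. A random closed subspace $V$ is covariant if its orthogonal projection $P_V$ is. Let $1_Q$ denote multiplication by the indicator of the unit cube, and set
\[
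\dim V=\E\|P_V1_Q\|_{\HS}^2 .
\]
This is a von Neumann dimension (see~\cite{Luck}). From the definition,
\[
\dim\PW(\Omega')=(2\pi)^{-d}|\Omega'|,\qquad \dim\ell^2(A)^m=m\rho(A).
\]
The dimension is additive over orthogonal sums and continuous along monotone sequences, and it vanishes only when $V=0$ almost surely.

For a covariant operator $T$, splitting the target into unit cubes and translating gives $\E\|T1_Q\|_{\HS}^2=\E\|T^*1_Q\|_{\HS}^2$. Applying this to the partial isometry in the polar decomposition of $TP_V$ yields
\begin{equation}\label{e:ranknull}
\dim V=\dim(V\cap\ker T)+\dim\overline{TV}.
\end{equation}
In particular, intersecting with a subspace of codimension $c$ lowers the dimension by at most $c$. We write $\rk T$ for the dimension of the closure of the range of $T$.

If the points of $A$ are $\delta$-separated, then the Sobolev inequality on balls and Plancherel's theorem give
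\begin{equation}\label{e:PP}
\sum_{z\in A}\sup_{|x-z|\le1}|\partial^\beta\psi(x)|^2\le C(\delta,\beta,\Omega')\|\psi\|_2^2,\qquad\psi\in\PW(\Omega').
\end{equation}
So restriction to $A$ is covariant. Every invariant set is an increasing union of separated invariant sets, and hence~\eqref{e:ranknull} gives, for all invariant $A$,
\begin{equation}\label{e:count}
\dim H(A,\Omega')\ge(2\pi)^{-d}|\Omega'|-\rho(A).
\end{equation}

\section{Proof of Theorem~\ref{t:main}}

We use the following standard facts. Almost surely $F$ is real analytic, its derivatives grow at most polynomially, and its Fourier transform is supported in $\overline\Omega$. The Jacobian matrix $F'(z)$ is invertible at every zero. For $m\geq1$ and measurable $\Phi\ge0$, the Kac--Rice formula~\cite[Chapter~6]{AW} states that
\begin{equation}\label{e:KR}
\E\sum_{\mathbf z}\Phi(F,\mathbf z)=\int q_{\mathbf z}(0)\,\E\Big[\Phi(F,\mathbf z)\prod_{j=1}^m|\det F'(z_j)|\ \Big|\ F(\mathbf z)=0\Big]\,d\mathbf z ,
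\end{equation}
where the sum is over $m$-tuples of distinct zeros and $q_{\mathbf z}$ is the density of $F(\mathbf z)=(F(z_1),\dots,F(z_m))$.

It is convenient to realize the thinning as follows. Let $\eta$ be a unit Poisson process on $\R^d\times\R_+\times[0,1]$, independent of $F$. For $z\in Z$, consider the points of $\eta$ lying over the open ball around $z$ whose radius is half the distance from $z$ to $Z\setminus\{z\}$. Let $\theta_z$ be the last coordinate of the one with the smallest $\R_+$ coordinate. Given $F$, the marks $\theta_z$ are i.i.d.\ uniform. We put $Z_p=\{z:\theta_z<p\}$, so that $Z_1=Z$. The pair $(F,\eta)$ is mixing, so invariant events have probability $0$ or $1$.

\subsection{Uniqueness sets}
A {\bf selection} is an invariant subset of $Z$ which is a measurable function of $(F,\eta)$. It is {\bf $\delta$-regular} if its points are $\delta$-separated and satisfy $\|F'(z)^{-1}\|\le1/\delta$. Every selection is the increasing union, as $\delta\downarrow0$, of $\delta$-regular selections.

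\begin{proposition}\label{p:unique}
If $A$ is a selection with $\rho(A)>\rho_c$, then $H(A,\Omega)=0$ almost surely.
\end{proposition}

The proof rests on two lemmas. The first says that a perturbation which couples the kernel of an operator to its cokernel must increase the rank.

\begin{lemma}\label{l:rank}
Let $T_t,T,S$ be covariant operators with $\|T_t-T-tS\|\le Ct^2$. Let $P$ and $P'$ be the projections onto $\ker T$ and $\ker T^*$. Then
\[
\liminf_{t\to0}\rk T_t\ge\rk T+\rk(P'SP).
\]
\end{lemma}

\begin{proof}
Let $V$ and $V'$ be the spectral subspaces of $|T|$ and $|P'SP|$ for the interval $[\epsilon,\infty)$. They are orthogonal, since $V'\subset\ker T$. For $u\in V$ and $u'\in V'$,
\[
\|T_t(u+u'/t)-(Tu+Su')\|\le C'|t|(\|u\|+\|u'\|).
\]
We have $\|Tu+Su'\|\ge\|P'Su'\|\ge\epsilon\|u'\|$ and $\epsilon\|u\|\le\|Tu+Su'\|+\|S\|\|u'\|$. Thus $\|Tu+Su'\|\ge c(\|u\|+\|u'\|)$ for a deterministic $c>0$, and $T_t$ is injective on $V\oplus V'$ for small $t\neq0$. By~\eqref{e:ranknull}, $\rk T_t\ge\dim V+\dim V'$. Now let $\epsilon\to0$.
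\end{proof}

Let $G$ be a copy of $F$ independent of $(F,\eta)$, and set $F_t=F\cos t+G\sin t$. Then $(F_t,\eta)$ has the same law as $(F,\eta)$. By the implicit function theorem each $z\in Z$ extends to a smooth path $z_t$ of zeros of $F_t$ for small $t$, with initial velocity
\[
v_z=-F'(z)^{-1}G(z).
\]
Fix a $\delta$-regular selection $A$. For $k\ge1$ and $\psi\in\PW(\Omega)$ define
\[
T^{(k)}\psi=\big(\partial^\beta\psi(z)\big)_{z\in A,\,|\beta|<k},\qquad
S^{(k)}\psi=\big(v_z\cdot\nabla\partial^\beta\psi(z)\big)_{z\in A,\,|\beta|<k}.
\]

\begin{lemma}\label{l:variation}
If $\psi$ is an $(F,\eta)$-measurable element of $\ker T^{(k)}$, then almost surely $S^{(k)}\psi$ lies in the closure of the range of $T^{(k)}$.
\end{lemma}

\begin{proof}
We drop the superscript and let $m$ be the number of multi-indices with $|\beta|<k$. Let $A_N$ be the set of $z\in A$ whose path is defined for $|t|\le1/N$ and satisfies $|\dot z_t|+|\ddot z_t|\le N$ there. These sets are invariant and increase to $A$, so
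\[
\epsilon_N:=m\big(\rho(A)-\rho(A_N)\big)\to0 .
\]
Let $E_N$ denote restriction to $A_N$, and put $T_{N,t}\psi=(\partial^\beta\psi(z_t))_{z\in A_N,|\beta|<k}$. By~\eqref{e:PP} and Taylor's theorem, $E_NS$ and $T_{N,t}$ are covariant and
\[
\|T_{N,t}-E_NT-tE_NS\|\le C_Nt^2 .
\]

We claim that
\begin{equation}\label{e:track}
\rho\big(\{z\in A_N:z_t\notin A(F_t,\eta)\}\big)\to0\qquad\text{as }t\to0 .
\end{equation}
Consider the measure $\mathcal C=\E\sum_{z\in Z}\delta_{(F,\eta,z)}$. It is a Borel measure on a Polish space, and is finite when $z$ is restricted to a ball. For small $t$ the map $z\mapsto z_t$ is injective on $A_N$, so
\[
\E\sum_{z\in A_N}\delta_{(F_t,\eta,z_t)}\le\mathcal C .
\]
For bounded continuous $\Phi$, dominated convergence gives
\[
\E\sum_{z\in A_N\cap Q}|\Phi(F_t,\eta,z_t)-\Phi(F,\eta,z)|\to0 .
\]
By the preceding inequality and approximation in $L^1(\mathcal C)$, this extends to all bounded measurable $\Phi$. Taking the indicator of $\{z\in A(F,\eta)\}$ proves~\eqref{e:track}.

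The operator $T$ built from $(F_t,\eta)$ has the same rank as $T$. A function in its kernel satisfies all the equations $T_{N,t}\psi=0$, except possibly those indexed by the set in~\eqref{e:track}. Therefore
\[
\limsup_{t\to0}\rk T_{N,t}\le\rk T\le\rk(E_NT)+\epsilon_N .
\]
Let $\cR=\ker T^*$ and $\cR_N=\cR\cap\ell^2(A_N)^m=\ker(E_NT)^*$. Since $\ker T\subset\ker E_NT$, Lemma~\ref{l:rank} gives
\[
\rk\big(P_{\cR_N}E_NSP_{\ker T}\big)\le\epsilon_N .
\]
The left side is non-decreasing in $N$, because the spaces $\cR_N$ increase. Hence it is zero for every $N$. Moreover $\dim\cR_N\ge\dim\cR-\epsilon_N$, so $\bigcup_N\cR_N$ is dense in $\cR$ almost surely.

Finally, $\E[\|S\psi\|^2\mid F,\eta]<\infty$ by regularity and~\eqref{e:PP}. So $S\psi$ is almost surely in $\ell^2(A)^m$. It is orthogonal to every $\cR_N$, and therefore to $\cR$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:unique}]
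Shrinking $A$ enlarges $H(A,\Omega)$, so we may assume that $A$ is $\delta$-regular. The space $\cR=\ker(T^{(1)})^*$ consists of the $c\in\ell^2(A)$ such that
\[
\sum_z\bar c_z\psi(z)=0\qquad\text{for all }\psi\in\PW(\Omega).
\]
Its dimension is at least $\rho(A)-\rho_c>0$. Replace $A$ by the selection $\{z\in A:P_\cR\delta_z\ne0\}$, which is almost surely non-empty. This does not change $\cR$, and now every point of $A$ lies in the support of some element of $\cR$.

Let $H=H(A,\Omega)$. We show by induction on $k$ that the functions in $H$ vanish to order $k$ on $A$, that is, $\ker T^{(k)}=H$. Since they are analytic, this proves that $H=0$. The case $k=1$ is the definition. In each step it suffices to consider $\psi=P_H\phi$, with $\phi$ in a fixed countable dense subset of $\PW(\Omega)$.

\emph{From $k=1$ to $k=2$.} Define the row vectors $\lambda_z=\nabla\psi(z)^TF'(z)^{-1}$. They are square summable over $A$, and $(S^{(1)}\psi)_z=-\lambda_zG(z)$. Let $c=P_\cR\delta_w$ for some $w\in A$. By Lemma~\ref{l:variation}, $\sum_z\bar c_z\lambda_zG(z)=0$ almost surely. The coefficients are summable, and computing the variance given $(F,\eta)$ shows that
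\[
\sum_{j=1}^d\int\Big|\sum_{z\in A}\bar c_z\lambda_{z,j}e^{i\xi\cdot z}\Big|^2s(\xi)\,d\xi=0 .
\]
As $s>0$ on $\Omega$, it follows that $(\bar\lambda_{z,j}c_z)_z\in\cR$ for each $j$. These vectors $c$ span a dense subspace of $\cR$. So $\cR$ is invariant under the compact diagonal operator $M$ with entries $\bar\lambda_{z,j}$.

Suppose that $M$ has an eigenvalue $\mu\ne0$. The set $I=\{z:\bar\lambda_{z,j}=\mu\}$ is finite. The spectrum of $M$ is countable and $\mu$ is isolated in it, so by Runge's theorem the projection onto $\ell^2(I)$ is a norm limit of polynomials in $M$. This projection therefore preserves $\cR$. But $\cR$ contains no non-zero vector of finite support, because distinct exponentials are linearly independent on $\Omega$. Hence every element of $\cR$ vanishes on $I$, contrary to our choice of $A$. Thus $\lambda=0$, and $\nabla\psi$ vanishes on $A$.

\emph{From $k\ge2$ to $k+1$.} Let $V_k$ be the closure of the range of $T^{(k)}$. Since $\ker T^{(k)}=\ker T^{(1)}$, we have $\dim V_k=\dim V_1$. The projection onto the coordinates with $\beta=0$ maps $V_k$ onto a dense subspace of $V_1$. By~\eqref{e:ranknull} it is injective on $V_k$.

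By Lemma~\ref{l:variation}, $S^{(k)}\psi\in V_k$. Its coordinates with $\beta=0$ are $v_z\cdot\nabla\psi(z)=0$, so $S^{(k)}\psi=0$. Given $(F,\eta)$, each $v_z$ has a density. Hence $\nabla\partial^\beta\psi(z)=0$ for all $z\in A$ and $|\beta|<k$, which completes the induction.
\end{proof}

\subsection{Reconstruction above the critical intensity}\label{s:rec}
Let $\Omega_\epsilon$ be the open $\epsilon$-neighbourhood of $\Omega$. The {\bf hull} of a set $\omega\subset\R^d$ is
\[
\widehat\omega=\bigcup_{\epsilon>0}\{x:\psi(x)=0\text{ for all }\psi\in H(\omega,\Omega_\epsilon)\}.
\]
It is increasing in $\omega$. If $\omega\subset Z$ then $\widehat\omega\subset Z$. Indeed, given $x\notin Z$ and $\epsilon>0$, take a Schwartz function $\chi$ with $\chi(x)\neq0$ whose Fourier transform is supported in $B_{\epsilon/2}$. (Throughout, $B_r$ is the open ball of radius $r$ around the origin.) Then the functions $\chi F_j$ lie in $H(\omega,\Omega_\epsilon)$ and do not all vanish at $x$.

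\begin{proposition}\label{p:hull}
Let $0<p\le1$ and $p\rho>\rho_c$. Almost surely every $z\in Z$ lies in the hull of $Z_p\setminus\{z\}$. In particular the hull of $Z_p$ is $Z$.
\end{proposition}

\begin{proof}
Choose $q<p$ with $q\rho>\rho_c$, and write $H_u=H(Z_u,\Omega_\epsilon)$. By Proposition~\ref{p:unique}, $H_q\cap\PW(\Omega)=0$. Since $\partial\Omega$ is null,
\begin{equation}\label{e:small}
\dim H_q\le(2\pi)^{-d}|\Omega_\epsilon\setminus\Omega|\to0\qquad\text{as }\epsilon\to0 .
\end{equation}
Let $b_\epsilon(u)$ be the intensity of the zeros $z$ at which some function in $H(Z_u\setminus\{z\},\Omega_\epsilon)$ does not vanish. It is non-increasing in $u$.

Let $I$ be the set of $z\in Z$ such that $q\le\theta_z<p$ and evaluation at $z$ is a non-zero functional on $H_{\theta_z}$. Since $\theta_z$ is independent of $F$ and of the other marks,
\[
\rho(I)=\int_q^pb_\epsilon(u)\,du\ge(p-q)\,b_\epsilon(p).
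\]
For $z\in I$, let $e_z\in H_{\theta_z}$ be the vector representing that functional, divided by its norm. If $\theta_w>\theta_z$ then $e_w$ belongs to $H_{\theta_z}$ and vanishes at $z$, so it is orthogonal to $e_z$. Thus $\delta_z\mapsto e_z$ is a covariant isometry from $\ell^2(I)$ into $H_q$, and $\rho(I)\le\dim H_q$.

By~\eqref{e:small}, $b_\epsilon(p)\to0$ as $\epsilon\to0$. The zeros $z$ which are not in the hull of $Z_p\setminus\{z\}$ therefore have intensity zero.
\end{proof}

\subsection{Absolute continuity below the critical intensity}\label{s:ac}
In this subsection $0<p\le1$ and $p\rho<\rho_c$. Choose a symmetric open set $\Omega'$ with $(2\pi)^{-d}|\Omega'|>p\rho$, and $\epsilon>0$ such that $K=\overline{\Omega'}+\overline{B_\epsilon}$ is contained in $\Omega$. By~\eqref{e:count} and ergodicity, $H=H(Z_p,\Omega')$ is almost surely non-zero.

Fix a real $\phi\in\PW(\Omega')$ and a real Schwartz function $\chi$ whose Fourier transform is supported in $B_\epsilon$. Put
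\[
g=\chi\,P_H\phi .
\]
This is a real analytic, real valued Schwartz function with spectrum in $K$. It vanishes on $Z_p$ and depends only on $Z_p$.

\begin{proposition}\label{p:shift}
For Lebesgue almost every $y\in\R^d$, the law of $F+gy$ is absolutely continuous with respect to that of $F$. If $p<1$, then the law of $(F+gy,Z_p)$ is absolutely continuous with respect to that of $(F,Z_p)$.
\end{proposition}

Write $N(F,U)$ for the number of zeros of $F$ in a set $U$, and $\sigma(\cdot)$ for the smallest singular value of a matrix.

\begin{lemma}\label{l:far}
There is a constant $C$ such that almost surely, for all large integers $r$,
\begin{gather*}
|F|+\sigma(F')\ge r^{-C}\ \text{ on }B_r,\qquad |F|\ge r^{-C}\ \text{ on }\partial B_r,\\
N(F,B_r)\le r^C .
\end{gather*}
Consequently, almost surely, for every bounded set $\mathcal B$ of $\R^d$-valued Schwartz functions and all large integers $b$,
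\begin{equation}\label{e:far}
N(F+h,B_r\setminus B_b)=N(F,B_r\setminus B_b)\quad\text{for all $h\in\mathcal B$ and integers $r>b$}.
\end{equation}
\end{lemma}

\begin{proof}
Outside events of summable probability, the first two derivatives of $F$ are bounded by $r$ on $B_r$, and $N(F,B_r)\le r^{d+2}$. At a fixed point, $F$ and $F'$ are independent non-degenerate Gaussians, so
\[
\P(|F|\le t)=O(t^d),\qquad \P(|F|+\sigma(F')\le t)=O(t^{d+1}).
\]
Take union bounds over nets of mesh $t/r$ in $\partial B_r$ and $B_r$. They show that the two lower bounds fail at level $t$ with probability $O(r^{2d}t)$. Choose $t=r^{-2d-2}$ and apply the Borel--Cantelli lemma.

For~\eqref{e:far}, let $b$ be large and $0\le u\le1$. By the bounds just proved, $F+uh$ has no zero on $\partial B_b\cup\partial B_r$ and no degenerate zero between these spheres. The number of its zeros there is therefore constant in $u$.
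\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:shift}]
We first choose $y$ so that almost surely all the zeros of $F+gy$ are non-degenerate. On $\{g\ne0\}$ this holds whenever $-y$ is a regular value of $F/g$. A zero $z$ with $g(z)=0$ belongs to $Z$, and there
\begin{equation}\label{e:jac}
\det(F+gy)'(z)=\big(1+\nabla g(z)\cdot F'(z)^{-1}y\big)\det F'(z).
\end{equation}
So by the theorems of Sard and Fubini, almost every $y$ will do.

For a finite set $\omega$ let $h_\omega=y\chi P_{H(\omega,\Omega')}\phi$. For a Schwartz function $h$ with spectrum in $K$, define $h^\sharp$ by dividing its Fourier transform by $(2\pi)^ds$. The map $h\mapsto h^\sharp$ is continuous in the Schwartz topology, since $s$ is smooth and positive near $K$. Moreover $h$ is the covariance of $F$ with $\int F\cdot h^\sharp$.

Consider the measure
\[
\mu_r=\E\sum_{\omega\subset Z\cap B_r}\delta_{(F,\omega)} .
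\]
By~\eqref{e:KR}, under $\mu_r$ and given $\omega$, the field has the Gaussian law conditioned to vanish on $\omega$, weighted by $\prod_{z\in\omega}|\det F'(z)|$. Since $h_\omega$ vanishes on $\omega$, the variable $\int F\cdot h_\omega^\sharp$ is independent of $F|_\omega$, and the Cameron--Martin formula applies to the conditioned law. It gives, for $\Phi\ge0$,
\begin{equation}\label{e:CM}
\int\Phi(F+h_\omega,\omega)\,L(F,\omega)\,d\mu_r\le\int\Phi(F,\omega)\,d\mu_r,
\end{equation}
where
\[
L(F,\omega)=\exp\Big(-\int F\cdot h_\omega^\sharp-\frac12\int h_\omega\cdot h_\omega^\sharp\Big)\prod_{z\in\omega}\frac{|\det(F+h_\omega)'(z)|}{|\det F'(z)|}.
\]

Let $\omega_r=Z_p\cap B_r$ and $h_r=h_{\omega_r}$. With the convention $0^0=1$, the law of $(F,\omega_r)$ has density
\[
w_r(F,\omega)=p^{|\omega|}(1-p)^{N(F,B_r)-|\omega|}
\]
with respect to $\mu_r$. Fix an integer $b$. Let $\widetilde Z$ be the thinning of $Z$ which keeps the zeros in $B_b$ with probability $1/2$ and the others with probability $p$. For $r>b$ the law of $(F,\widetilde Z\cap B_r)$ has density
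\[
\widetilde w_r(F,\omega)=2^{-N(F,B_b)}p^{|\omega\setminus B_b|}(1-p)^{N(F,B_r\setminus B_b)-|\omega\setminus B_b|}.
\]
Applying~\eqref{e:CM} to $\Phi\widetilde w_r$ yields
\begin{equation}\label{e:finite}
\E\big[\Phi(F+h_r,\omega_r)\Lambda_r\big]\le\E\,\Phi(F,\widetilde Z\cap B_r),
\end{equation}
where
\[
\Lambda_r=L(F,\omega_r)\,\frac{\widetilde w_r(F+h_r,\omega_r)}{w_r(F,\omega_r)} .
\]

Now let $r\to\infty$ through the integers. The spaces $H(\omega_r,\Omega')$ decrease to $H$, so the projections of $\phi$ converge in $L^2$. Their spectra are bounded, so they also converge uniformly with all derivatives. Hence $h_r\to gy$ in the Schwartz topology.

The exponential factor in $L(F,\omega_r)$ therefore has a positive limit. So does the product. Indeed, its factors have the form given by~\eqref{e:jac}, and by Lemma~\ref{l:far} their distances from $1$ are dominated by a summable sequence. None of the limiting factors vanishes, by our choice of $y$.

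Let $\mathcal E_b$ be the event that~\eqref{e:far} holds with $h=h_r$ for all $r>b$. On $\mathcal E_b$ the ratio in $\Lambda_r$ is at least $2^{-N(F+h_r,B_b)}$. This stays bounded away from zero, because the zeros of $F+gy$ are non-degenerate. Thus $\Lambda=\liminf\Lambda_r>0$ on $\mathcal E_b$.

For bounded continuous $\Phi\ge0$, Fatou's lemma and~\eqref{e:finite} give
\[
\E\big[\Phi(F+gy,Z_p)\Lambda\big]\le\E\,\Phi(F,\widetilde Z).
\]
This is an inequality between finite Borel measures, so it extends to all measurable $\Phi\ge0$. Hence on $\mathcal E_b$ the law of $(F+gy,Z_p)$ is absolutely continuous with respect to that of $(F,\widetilde Z)$. When $p<1$ the latter is equivalent to the law of $(F,Z_p)$. By Lemma~\ref{l:far}, almost surely $\mathcal E_b$ occurs for some $b$, and both assertions follow.
\end{proof}

\begin{lemma}\label{l:nondeg}
There is a countable family of pairs $(\phi,\chi)$ such that almost surely, for at least one of them, $g\not\equiv0$ and the Jacobian determinant of $F/g$ is non-zero almost everywhere.
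\end{lemma}

\begin{proof}
Let $\phi$ range over a countable dense set of real functions in $\PW(\Omega')$. Let $\chi$ range over $\chi_0,x_1\chi_0,\dots,x_d\chi_0$ for a fixed $\chi_0\not\equiv0$. Almost surely $g_0=\chi_0P_H\phi\not\equiv0$ for some $\phi$. With $Y=(F')^{-1}F$ we have, almost everywhere,
\[
\det(F/g)'=g^{-d-1}(g-Y\cdot\nabla g)\det F' .
\]
By analyticity this vanishes either almost everywhere or only on a null set. If it vanished almost everywhere for each of $g_0,x_1g_0,\dots,x_dg_0$, then $g_0Y_j=0$ for all $j$. This would force $F\equiv0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
\begin{proof}
Suppose that $\rho>\rho_c$. Choose $p<1$ with $p\rho>\rho_c$, and let $B$ be a ball. Given $F$, the event $Z_p\cap B=\emptyset$ has positive probability and is independent of $Z_p\setminus B$. So Proposition~\ref{p:hull} implies that
\begin{equation}\label{e:tail}
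\text{the hull of $Z_p\setminus B$ is almost surely $Z$.}
\end{equation}
By monotonicity the hull of $Z\setminus B$ is also $Z$. Two conditionally independent copies of $Z$ given $Z\setminus B$ must then coincide, so $Z$ is maximally rigid.

Thus there are measurable maps $\Psi_r$ such that almost surely $Z\cap B_r=\Psi_r(Z\setminus B_r)$ for all integers $r$. After inserting or deleting a point this identity fails for all large $r$. Hence $Z$ is insertion and deletion singular.

Now suppose that $\rho<\rho_c$, and apply Section~\ref{s:ac} with $p=1$. Fix $(\phi,\chi)$ for which the conclusion of Lemma~\ref{l:nondeg} has positive probability. On that event the image of $\{g\neq0\}$ under $-F/g$ contains an open set. For $y$ in this image, $F+gy$ has a zero outside $Z$. By Fubini's theorem we can therefore fix $y$ such that Proposition~\ref{p:shift} holds and, with positive probability, $F+gy$ has a zero outside $Z$.

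The field $F+gy$ also vanishes on $Z$, and by~\eqref{e:far} it has no other zeros outside a large ball. So for some $b$, with positive probability, the zero sets of $F$ and $F+gy$ agree outside $B_b$ and have different numbers of points inside. If a measurable function of the zeros of $F$ outside $B_b$ gave the number inside almost surely, then by absolute continuity it would do the same for $F+gy$. This is a contradiction, so $Z$ is not rigid.
\end{proof}

\section{Proof of Theorem~\ref{t:thin}}

\begin{proof}
Let $p\rho>\rho_c$. The reconstruction of $Z$ is~\eqref{e:tail}. By Proposition~\ref{p:hull}, almost surely every point of $Z_p$ lies in the hull of the others. This measurable property fails for $Z_p\cup\{X\}$, since the hull of $Z_p$ is $Z$ and almost surely $X\notin Z$. So $Z_p$ is insertion singular.

Let $p\rho<\rho_c$, and let $\mathcal N$ be a measurable set of configurations with $\P(Z_p\in\mathcal N)=0$. We must show that
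\[
M=\{x:Z_p\cup\{x\}\in\mathcal N\}
\]
almost surely has Lebesgue measure zero. Given $F$, adding a specified zero to $Z_p$ changes at most one coin, so almost surely $F$ has no zero in $M$. This is a property of the pair $(F,Z_p)$. By Proposition~\ref{p:shift}, for almost every $y$, almost surely $F+gy$ has no zero in $M$.

By Fubini's theorem, almost surely the image of $M\cap\{g\ne0\}$ under $-F/g$ is a null set. This holds simultaneously for all the pairs $(\phi,\chi)$ in Lemma~\ref{l:nondeg}. For one of them $F/g$ is a local diffeomorphism outside a closed null set, so $M$ is null.
\end{proof}

\section{Zeros in several complex variables}

In this section we prove Theorem~\ref{t:gaf}. The argument is the one above, with Fock spaces in place of the spaces $\PW$. The only step which needs a new proof is~\eqref{e:small}.

For $\alpha>0$ let $\cF_\alpha$ be the space of entire functions $\psi$ with $\psi e^{-\alpha|z|^2/2}\in L^2(\C^n)$. We regard it as a subspace of $L^2(\C^n)$ through this weight. The operators
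\[
W^\alpha_a\psi(z)=\psi(z+a)\,e^{-\alpha z\cdot\bar a-\alpha|a|^2/2}
\]
are unitary on $\cF_\alpha$. In $L^2$ each of them is a translation followed by multiplication by a unimodular function, and $W^\alpha_aW^\alpha_b$ is a unimodular constant times $W^\alpha_{a+b}$. Write $W_a=W^1_a$.

\begin{proof}[Proof of Theorem~\ref{t:gaf}]
The law of $f$ is invariant under $W_a$, which translates the zeros. The action is mixing, since $W_a\to0$ weakly on $\cF_1$ as $|a|\to\infty$. The Kac--Rice formula gives $\rho=\pi^{-n}\E|\det f'(0)|^2=n!/\pi^n$.

\emph{Dimension.} Let translations act on $\cF_\alpha$ by $W^\alpha_a$. Let them act on $\ell^2(A)^m$ with the matching phases, so that $\psi\mapsto(\partial^\beta W^\alpha_z\psi(0))_{z,\beta}$ is covariant. Phases do not affect the Hilbert--Schmidt norms in Section~\ref{s:dim}, so~\eqref{e:ranknull} holds. The reproducing kernel of $\cF_\alpha$ is $(\alpha/\pi)^ne^{\alpha z\cdot\bar w}$, and hence $\dim\cF_\alpha=(\alpha/\pi)^n$. Cauchy's estimates give~\eqref{e:PP} for the functions $W_z^\alpha\psi$ near $0$, and~\eqref{e:count} follows.

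\emph{Uniqueness.} In the proof of Proposition~\ref{p:unique}, replace $\PW(\Omega)$ by $\cF_1$. Replace $\partial^\beta\psi(z)$, $F'(z)$ and $G(z)$ by $\partial^\beta W_z\psi(0)$, $(W_zf)'(0)$ and $W_zG(0)$. Define $T_{N,t}$ using $\partial^\beta W_{z_t-z}W_z\psi(0)$, which differs from $\partial^\beta W_{z_t}\psi(0)$ by a phase.

The derivative of $W_{z_t-z}u(w)$ at $t=0$ is $v_z\cdot\nabla u(w)-(w\cdot\bar v_z)u(w)$. When $u$ vanishes to order $k$ at $0$, the second term has no derivatives of order less than $k$ there. So the formula for $S^{(k)}$ is unchanged on $\ker T^{(k)}$, which is the only place it is used.

In the step from $k=1$ to $k=2$, the variance of $\sum_za_zW_zG_j(0)$ is a constant times the squared norm of the functional $\psi\mapsto\sum_za_zW_z\psi(0)$ on $\cF_1$. Finitely many point evaluations are linearly independent, since $\cF_1$ contains the polynomials. The proof therefore applies, and shows that a selection of intensity greater than $\pi^{-n}$ is a uniqueness set for $\cF_1$.

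\emph{Reconstruction.} Define the hull using $\cF_{1+\epsilon}$ in place of $\PW(\Omega_\epsilon)$. Almost surely $f_j\in\cF_{1+\epsilon}$ for all $\epsilon>0$, so hulls of subsets of $Z$ lie in $Z$.

To prove that $\dim H_q\to0$ as in~\eqref{e:small}, take a $\delta$-regular selection $A\subset Z_q$ with $\rho(A)>\pi^{-n}$. Let $T_\alpha\psi=(W^\alpha_z\psi(0))_{z\in A}$ for $\psi\in\cF_\alpha$. The matrix $T_\alpha T_\alpha^*$ has entries
\[
(\alpha/\pi)^n\exp\big(\alpha(z\cdot\bar w-|z|^2/2-|w|^2/2)\big),
\]
whose moduli are $(\alpha/\pi)^ne^{-\alpha|z-w|^2/2}$. Let $\nu_\alpha$ be the measure which assigns to a Borel set the dimension of the corresponding spectral subspace of $T_\alpha T_\alpha^*$. Its $k$th moment is
\[
\E\sum_{z\in A\cap Q}(T_\alpha T_\alpha^*)^k(z,z),
\]
which is continuous in $\alpha$ by dominated convergence. The supports are uniformly bounded near $\alpha=1$, so $\nu_\alpha\to\nu_1$ weakly as $\alpha\to1$. Hence
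\[
\liminf_{\alpha\to1}\rk T_\alpha=\liminf_{\alpha\to1}\nu_\alpha\big((0,\infty)\big)\ge\nu_1\big((0,\infty)\big)=\pi^{-n},
\]
where the last equality holds because $T_1$ is injective. So $\dim\ker T_\alpha\to0$, and $H_q\subset\ker T_{1+\epsilon}$. The rest of Section~\ref{s:rec} is unchanged. This gives reconstruction and insertion singularity for $p>1/n!$, and maximal rigidity for $n\ge2$.

\emph{Tolerance.} Let $p<1/n!$, and choose $\alpha<1$ with $(\alpha/\pi)^n>p\rho$. In Section~\ref{s:ac} use $\cF_\alpha$ in place of $\PW(\Omega')$. Take $\phi\in\cF_\alpha$, $\chi\in\{1,z_1,\dots,z_n\}$ and $y\in\C^n$. The projections of $\phi$ converge in $\cF_\alpha$, so $h_r\to gy$ locally uniformly and
\[
|W_zh_r(0)|+\|(W_zh_r)'(0)\|\le Ce^{-c|z|^2}\qquad\text{uniformly in }r .
\]
This bound replaces convergence in the Schwartz topology. Lemma~\ref{l:far} holds, by the same net argument, for $|W_zf(0)|$ and $\sigma((W_zf)'(0))$. In $L$ the complex Jacobians are squared, and the exponential factor becomes
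\[
\exp\Big(-\pi^{-n}\int\big(2\operatorname{Re}f\cdot\bar h_\omega+|h_\omega|^2\big)e^{-|z|^2}\Big),
\]
which converges along $\omega_r$ by dominated convergence. Proposition~\ref{p:shift} and Lemma~\ref{l:nondeg} follow as before. The proof of Theorem~\ref{t:thin} then shows that $Z_p$ is insertion tolerant.
\end{proof}

\end{document}
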